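\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\renewcommand{\thepart}{\Roman{part}}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\vskip2mm\noindent\underline{#1}.}

\begin{document}

\title[Arbitrary genus]{Limits of embedded minimal surfaces with a lower bound on the injectivity radius; Arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a compactness theorem for embedded minimal surfaces in $\RR^3$ that are simply connected on a fixed scale. No bound on the genus or the area is assumed.

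If the curvatures of such a sequence blow up somewhere, then a subsequence converges to a foliation of all of $\RR^3$ by parallel planes, away from a discrete family of lines orthogonal to the planes. This was proven by Colding and Minicozzi for disks and for surfaces of fixed genus.

As a consequence, we prove a conjecture of Meeks, P\'erez and Ros: The singular lamination in their local picture theorem on the scale of topology never occurs.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper describes how embedded minimal surfaces can degenerate when their injectivity radius stays bounded from below. The genus is arbitrary. Most of the work goes into showing that a limit of such surfaces cannot spiral into a plane from one side.

Throughout, $\Sigma_j\subset B_{R_j}\subset\RR^3$ is a sequence of compact embedded minimal surfaces with $\partial\Sigma_j\subset\partial B_{R_j}$ and $R_j\to\infty$. We call the sequence \emph{simply connected on the unit scale} if, for each compact set $K$ and all large $j$,
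\begin{equation}\label{e:sc}
\text{every component of $B_1(x)\cap\Sigma_j$, $x\in K$, is a disk.}
\end{equation}
By the chord-arc bounds of \cite{CM6} and \cite{MeRo2}, a uniform lower bound for the injectivity radius gives \eqref{e:sc} after one fixed dilation.\footnote{In the ULSC condition of \cite{CM5}, the radius is allowed to depend on $K$. For us it is essential that it does not.}

After passing to a subsequence, there is a closed \emph{singular set} $\cS$ so that the curvatures blow up in every ball centered on $\cS$ and are locally bounded off $\cS$. Moreover, the $\Sigma_j$ converge in $\RR^3\setminus\cS$ to a minimal lamination $\cL'$; see \cite{CM4}.

In the known examples with $\cS\neq\emptyset$, the limit is a foliation by planes and $\cS$ is a union of lines. Shrinking helicoids give one line and the Riemann examples give two. The surfaces of Traizet and Weber, \cite{TW}, give larger finite configurations, and the doubly periodic Scherk surfaces give infinitely many lines. In the last two cases, the genus is unbounded. Our main theorem is that nothing else can happen:

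\begin{Thm}\label{t:main}
Let $\Sigma_j$ be simply connected on the unit scale, with limit lamination $\cL'$ and singular set $\cS\neq\emptyset$. After a rotation of $\RR^3$:
\begin{enumerate}
\item[(A)] $\cL'$ is the foliation $\{x_3=t\}_{t\in\RR}$ with $\cS$ removed.
\item[(B)] $\cS$ is a union of vertical lines. The distance between any two of them is at least a universal positive constant.
\end{enumerate}
\end{Thm}

Near each line, $\Sigma_j$ is a double spiral staircase; the precise statement is Proposition \ref{p:col}.

For disks, Theorem \ref{t:main} is the lamination theorem of Colding and Minicozzi, \cite{CM4}, combined with Meeks' regularity theorem for the singular curve, \cite{Me}. The case of fixed genus is in \cite{CM5}; then there are at most two lines. Meeks, P\'erez and Ros, \cite{MePRs1}, \cite{MePRs2}, studied arbitrary genus. They showed that a limit plane passes through each singular point, but left open whether there can be non-flat leaves next to these planes.

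For this reason, their \emph{local picture theorem on the scale of topology}, theorem 1.1 in \cite{MePRs1}, has three alternatives. The last one, item 6 there, is a singular lamination of $\RR^3$ with a non-flat leaf. They conjectured in \cite{MePRs1} that it does not occur. We confirm this:

\begin{Thm}\label{t:lp}
Let $\Sigma$ be a complete embedded minimal surface with injectivity radius zero in a homogeneously regular $3$-manifold. Dilate $\Sigma$ about the points of almost-minimal injectivity radius given by \cite{MePRs1}, so that the injectivity radius there becomes one. Then a subsequence converges to either
\begin{itemize}
\item a properly embedded minimal surface in $\RR^3$, smoothly and with multiplicity one; or
\item a minimal parking garage structure, i.e., a limit as in Theorem \ref{t:main}.
\end{itemize}
\end{Thm}

Theorem \ref{t:main} also gives a curvature estimate. In the one-sided curvature estimate of \cite{CM4}, the surface must avoid a half-space. Here a single small ball suffices:

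\begin{Cor}\label{c:ball}
Given $0<r<R$, there exist $R'$ and $C$ so that the following holds. Let $\Sigma\subset B_{R'}$ be a compact embedded minimal surface with $\partial\Sigma\subset\partial B_{R'}$ that meets each unit ball contained in $B_{R'}$ in disks. If $\Sigma$ misses some ball $B_r(y)\subset B_R$, then $|A|\le C$ on $B_R\cap\Sigma$.
\end{Cor}

All of these results are global. The disks in a unit ball constructed in \cite{CM7} have curvature blowing up at just one point, and their limit does spiral into a plane.

\subsection{Outline of the paper and overview of the proof}

Our starting point is the flux argument that rules out this spiralling in \cite{CM5}; cf. \cite{CM1}. If a leaf spirals into a plane at two points, then it contains separating closed curves near the plane with arbitrarily small vertical flux. This is incompatible with the positive flux through a higher level. The genus bound provides both the separating curves and the control of the ends. When the plane contains infinitely many singular points, the flux is free to spread out horizontally as it descends, and there is no longer a contradiction.

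We still compare the flux at the top and at the bottom of a slab. However, we weight the flux on each sheet by its \underline{separation} from the next sheet with the same orientation. Over a point of the plane, these separations add up to at most twice the height of the slab, however many sheets there are. A logarithmic cutoff on the plane then keeps the weighted flux from escaping.

Where the surface is graphical, the weighted flux satisfies an identity with a good sign. (Comparing nearby disjoint sheets in this way is in the spirit of the calibration argument of \cite{MePRs3}.) Near the axes of the staircases, we compare each point with the point one turn higher that has the same normal. The first order terms then cancel, and the second order terms can be absorbed by the good terms farther out.

Part I recalls earlier results and describes the surfaces near a singular point. Part II describes a limit that spirals into a plane and constructs the map from one sheet to the next. Part III contains the flux argument. The results above are deduced in Part IV.

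\part{The surfaces near the singular set}

We write $x=(z,x_3)$ with $z\in\CC$. The \emph{slope} of a surface at a point is $|\nabla u|$ if it is locally the graph of $u(z)$, and is $\infty$ if the tangent plane is vertical. A \emph{standard helicoid} is the surface
\begin{equation}
(s,\theta)\mapsto(i\,\sinh s\; e^{i\theta},\theta)\, ,
\end{equation}
or its image under a linear isometry that fixes the $x_3$-axis. Its slope at distance $d$ from the axis is $1/d$.

The results recalled in Section \ref{s:recall} remain true when the $\Sigma_j$ are minimal for metrics that converge to the Euclidean one. They are used in this form in \cite{MeRo2} and \cite{MePRs1}, and we allow this as well. In Parts II and III we work only with the limit, which is minimal in $\RR^3$.

\section{Results for disks and the planes through $\cS$}\label{s:recall}

The first result describes the limits of disks.

\begin{Thm}\label{t:disk}
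(\cite{CM4}, \cite{Me}, \cite{MeRo1}.) Suppose that the $\Sigma_j$ are disks and that their curvatures do not go to zero uniformly on compact sets. Then a subsequence converges in one of two ways:
\begin{itemize}
\item Smoothly, with multiplicity one, to a helicoid.
\item To a foliation of $\RR^3$ by parallel planes, away from a line that is orthogonal to the planes and along which the curvatures blow up.
\end{itemize}
\end{Thm}

In either case we call the distinguished line the \emph{axis}. The next two results are a form of the one-sided curvature estimate and the extension theorem for multi-valued graphs.

\begin{Thm}\label{t:one}
(Corollary 0.4 in \cite{CM4}.) There exist $c_0>1$ and $\epsilon_0>0$ with the following property. Let $\Sigma,\Sigma'\subset B_{c_0R}$ be disjoint embedded minimal surfaces with boundaries in $\partial B_{c_0R}$, both meeting $B_{\epsilon_0R}$. If $\Sigma$ is a disk, then $|A|\le1/R$ on each component of $B_R\cap\Sigma$ that meets $B_{\epsilon_0R}$.
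\end{Thm}

\begin{Thm}\label{t:mv}
(Theorem 0.7 in \cite{CM4}; see also \cite{CM6}.) Given $\kappa>0$, there exist $C_1,C_2$ with the following property. Let $0\in\Sigma\subset B_R$ be an embedded minimal disk with $\partial\Sigma\subset\partial B_R$. Suppose that $s<R/C_1$ and
\begin{equation}\label{e:pair}
\sup_{B_{C_1s}\cap\Sigma}|A|^2\le4\,|A|^2(0)=4\,s^{-2}\, .
\end{equation}
After a rotation, $\Sigma\cap\{|x_3|\le\kappa|z|\}$ contains a $2$-valued graph over $\{C_1s\le|z|\le R/C_2\}$ with gradient at most $\kappa$.
\end{Thm}

A point and a scale as in \eqref{e:pair} are called a \emph{blow up pair}.

Finally, we need what is already known for sequences satisfying \eqref{e:sc}. Recall that a leaf is a \emph{limit leaf} if other local sheets of the lamination accumulate on it.

\begin{Thm}\label{t:planes}
(\cite{MePRs1}, \cite{MePRs2}.) Each point of $\cS$ lies in a plane $P$ such that $P\cap\cS$ is countable and $P\setminus\cS$ is a leaf of $\cL'$. The closure of any limit leaf of $\cL'$ is a plane.
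\end{Thm}

We call these planes $P$ the \emph{singular planes}. They are the collapsed leaves of \cite{CM5}, and they are flat because limit leaves are stable, \cite{MePRs3}. Since leaves are disjoint, the singular planes are parallel. From now on they are horizontal.

\section{The double spiral staircase at a singular point}

The next proposition is a consequence of the results for disks. What matters for us is that $\delta$ does not depend on the singular point.

\begin{Pro}\label{p:col}
Given $\eta\in(0,1)$, there exists $\delta\in(0,1)$ so that the following holds. Let $P=\{x_3=0\}$ be a singular plane and $p\in P\cap\cS$. For all large $j$, there are $\eta$-Lipschitz functions $c_j:[-\delta,\delta]\to\CC$ and $\rho_j:[-\delta,\delta]\to(0,\infty)$ such that:
\begin{enumerate}
\item The point $\gamma_j(t)=(c_j(t),t)$ is in $\Sigma_j$ and the tangent plane there is vertical. Inside $B_{1/\eta}$, the surface $\rho_j(t)^{-1}(\Sigma_j-\gamma_j(t))$ is a single normal graph over a standard helicoid, with $C^2$ norm at most $\eta$.
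\item If $(z,t)\in\Sigma_j$, $|t|\le\delta$, and $d=|z-c_j(t)|$ lies in $[\rho_j(t),\delta]$, then the slope at $(z,t)$ is at most $2\rho_j(t)/d+\eta$.
\end{enumerate}
Furthermore, $\gamma_j(0)\to p$ and $\rho_j(0)\to0$.
\end{Pro}

\begin{proof}
We first find functions satisfying (1), (2) and $|\gamma_j(0)-p|\le\delta/4$. If no $\delta$ works, then we get $\delta_k\to0$ and counterexamples $\Sigma_k'=\Sigma_{j_k}-p_k$, where $j_k$ can be taken as large as we like.

Taking $j_k$ large, we arrange two things. The curvature of $\delta_k^{-1}\Sigma'_k$ blows up at $0$. Also, this surface has points converging to $(1,0)$ and to $(i,0)$ whose tangent planes become horizontal; here we use that the leaf $P\setminus\cS$ is dense in $P$. By Theorem \ref{t:one}, if $x$ is close to $0$, then only one component of $B_{1/2}(x)\cap\Sigma'_k$ meets a fixed small ball about $0$. Hence the results for disks apply to all of the rescalings below.

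By Theorem \ref{t:disk}, a subsequence of $\delta_k^{-1}\Sigma_k'$ converges to a foliation with axis through $0$. One of the points $(1,0)$, $(i,0)$ is off the axis, so the foliation is horizontal.

\step{Step 1: Every axis is vertical} Suppose that $|x_k|\le5\delta_k$, $\lambda_k\le10\,\delta_k$, and $\lambda_k^{-1}(\Sigma_k'-x_k)$ converges as in Theorem \ref{t:disk}. Fix $\kappa>0$. There are blow up pairs whose distance to $x_k$ and whose scale are both $O(\lambda_k)$. For a helicoid, take points near the axis; for a foliation, use lemma 5.1 in \cite{CM3}.

Theorem \ref{t:mv} gives $2$-valued graphs with gradient at most $\kappa$ over planes $Q_k$, reaching from the scale $\lambda_k$ out to a fixed scale. Far from the axis, the tangent planes of the limit are almost orthogonal to the axis. Thus the axis is within $O(\kappa)$ of the normal to $Q_k$. The same reasoning on the scale $\delta_k$ shows that this normal is within $O(\kappa)$ of vertical. As $\kappa$ is arbitrary, the axis is vertical.

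\step{Step 2: Vertical tangent planes lie on helicoids} Suppose that $\Sigma_k'$ has a vertical tangent plane at $x_k\in B_{3\delta_k}$. Let $\lambda_k$ be the supremum of the $\lambda$ with $|A|\le1/\lambda$ on $B_\lambda(x_k)\cap\Sigma_k'$, so that $\lambda_k\le5\delta_k$. Theorem \ref{t:disk} applies to $\lambda_k^{-1}(\Sigma_k'-x_k)$. If the limit were a foliation, then it would be horizontal by Step 1. The origin would be off its axis, since $|A|\le1$ in $B_1$. This contradicts that the tangent plane is vertical. So the limit is a vertical helicoid.

It follows that the points of $B_{3\delta_k}\cap\Sigma'_k$ with vertical tangent plane form curves whose tangents tend uniformly to vertical. Along them, (1) holds with $\rho=\sqrt2/|A|$. This function changes by a factor tending to one over a distance $\rho$. After interpolating linearly on this scale, we may take it to be $\eta$-Lipschitz.

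At least one such curve passes within $o(\delta_k)$ of $0$. Indeed, blowing up at a point of almost maximal curvature near $0$ gives a helicoid, which is vertical by Step 1. This curve extends over $|t|\le\delta_k$, and we take it to be $\gamma$.

\step{Step 3: The proof of (2)} Consider points where (2) fails. If $d/\rho$ stays bounded, then the convergence to the helicoid gives a contradiction. Otherwise, dilate by $1/d$ about $\gamma(t)$. The curvature then blows up at the origin, so the limit is the horizontal foliation with axis through the origin. The slopes at our points therefore go to zero, which is again a contradiction.

Finally, (1), (2) and interior estimates for graphs give $|A|\le C/(d+\rho_j)$ near $p$. Since the curvature blows up at $p$, we get $\gamma_j(0)\to p$ and $\rho_j(0)\to0$.
\end{proof}

\part{A limit that spirals into a plane}

The main step in the proof of Theorem \ref{t:main} is the following ``properness'' statement:

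\begin{Thm}\label{t:proper}
If $P=\{x_3=0\}$ is a singular plane, then $\cS$ meets $\{0<x_3<h_0\}$ for every $h_0>0$.
\end{Thm}

{\it Throughout Parts II and III, we assume that $\cS\cap\{0<x_3<h_0\}=\emptyset$. We will reach a contradiction at the end of Part III.}

The constants are chosen in the following order. First, $T$ is a large absolute constant. Next, $\eta$ is small depending on $T$. Then $\delta\le h_0$ is given by Proposition \ref{p:col}. Finally, $\epsilon\le\eta\,\delta$ is small enough for (M3) below. The letter $C$ denotes absolute constants; in particular, these do \underline{not} depend on $T$. We write $o(1)$ for quantities that tend to zero with $\eta$ when $T$ is fixed, uniformly over all the singular points and all heights.

\section{The structure of the limit in a slab}

Let $M$ be the part of $\cL'$ in the open slab $\{0<x_3<\delta\}$.

\begin{Lem}\label{l:M}
The following hold:
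\begin{enumerate}
\item[(M1)] Distinct points of $P\cap\cS$ are at least $\delta$ apart. Each such point $p$ comes with $\eta$-Lipschitz functions $c$ and $\rho$ on $[0,\delta]$, with $c(0)=p$ and $0<\rho(t)\le\eta\,t$ for $0<t<\delta$. With these functions, $M$ satisfies (2) of Proposition \ref{p:col}, and it satisfies (1) for $0<t\le\delta/2$.
\item[(M2)] $M$ is properly embedded in the open slab.
\item[(M3)] The slope of $M$ is at most $\eta$ at any $(z,x_3)$ with $x_3\le3\epsilon$ and $\operatorname{dist}(z,P\cap\cS)\ge\delta/2$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (M1), pass to the limit in Proposition \ref{p:col}. The limit $\rho$ is positive because the slab contains no singular points. The points of $P$ within $\delta$ of $p$, other than $p$, are not singular by (2).

If (M2) failed, then a limit leaf would meet the slab. By Theorem \ref{t:planes}, it would be a plane, necessarily horizontal. This plane would contain a point $\gamma(t)=(c(t),t)$, where the tangent plane of $M$ is vertical. This is impossible.

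For (M3), note that $B_{\delta/4}(z,0)\cap\Sigma_j$ has a component converging to a disk in $P$. If $\epsilon/\delta$ is small, then Theorem \ref{t:one} gives $|A|\le C/\delta$ on an intrinsic ball of radius $\delta/C$ about the point. Since $x_3$ is positive and harmonic on $M$, the gradient estimate gives $|\nabla x_3|\le C\epsilon/\delta$.
\end{proof}

\subsection{The strips}
Fix $p\in P\cap\cS$. Our constructions are unaffected by reflection in a vertical plane, so we may assume that the helicoids along $\gamma$ are right-handed.

Choose a unit normal $\nu$ near $\gamma$, let $g$ be its stereographic projection, and set $dh=dx_3+i\,{*dx_3}$. The Gauss map of the helicoid is a local diffeomorphism. Hence $\zeta=s+i\theta=\log g$ is a conformal coordinate along $\gamma$, and $\gamma=\{s=0\}$. Let $X(\zeta)$ be the point with coordinate $\zeta$ and let $t(\theta)$ be the height of $X(i\theta)$. We abbreviate $\rho=\rho(t(\theta))$.

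The map $X$ embeds $\{|s|\le T+2,\ t(\theta)\le5\epsilon\}$ in $M$. We call its image the \emph{strip} of $p$, and call the part $|s|\le2$ the \emph{core}. Writing $dh=q\,d\zeta$, the Weierstrass representation reads
\begin{equation}\label{e:W}
\nu_3=\tanh s\, ,\qquad dz=\tfrac12\big(\overline{g^{-1}dh}-g\,dh\big)\, ,\qquad |dX|=\cosh s\,|q|\,|d\zeta|\, .
\end{equation}
By (M1), we have
\begin{equation}\label{e:q}
q=-i\,\rho\,(1+o(1))\quad\text{and}\quad dt/d\theta=\rho\,(1+o(1))\, .
\end{equation}
Moreover, $\rho$ changes by a factor $1+o(1)$ when $\theta$ changes by at most $CT$.

\subsection{The multi-valued graphs}
Fix $\theta$ with $t=t(\theta)\le4\epsilon$, and use polar coordinates $(r,\psi)$ about $c(t)$. Near $\gamma(t)$ and for $r\ge2\rho$, each half of the approximate helicoid is a multi-valued graph $u(r,\psi)$ with $|\psi|\le\eta^{-1/2}$. We normalize $\psi$ so that $u\approx t+\rho\,\psi$.

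Since $c$ and $\rho$ are $\eta$-Lipschitz, (M1) shows that
\begin{equation}\label{e:slope}
\text{the slope of $M$ is at most }3\rho/r+4\eta
\end{equation}
wherever $2\rho\le r\le\delta/4$ and $|x_3-t|\le r+2\eta^{-1/2}\rho$. We can therefore continue $u$ along rays out to $r=\delta/4$. Integrating \eqref{e:slope} shows that the graph stays in this region. It cannot reach $P$, since it stays away from $p$ and $P\setminus\cS$ is another leaf. Integrating \eqref{e:slope} also gives
\begin{equation}\label{e:height}
|u-t|\le r/10\qquad\text{for } r\ge e^T\rho/10\ \text{ and }\ |\psi|\le10\pi\, .
\end{equation}

The \emph{separation} is $w(r,\psi)=u(r,\psi+2\pi)-u(r,\psi)>0$. Exactly one sheet of $M$ lies between these two sheets. This is clear near the helicoid, and it persists along rays by \eqref{e:slope} and (M2).

The next lemma is a variant of estimates in \cite{CM1} and \cite{CM2}. Set $m(r)=\max_{|\psi|\le4\pi}|\nabla u|(r,\psi)$.

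\begin{Lem}\label{l:growth}
Dilate so that $\rho=1$, and let $L\ge4$ be at most the dilated value of $\epsilon$. Set $G=\max_{L/2\le r\le L}m(r)$. Then
\begin{align}
C^{-1}r^{-1/8}\le w\le C\,r^{1/8}&\qquad\text{for }3\le r\le2L,\ |\psi|\le8\pi\, ,\label{e:w}\\
m(r)\le C\,\big[\,G\,(L/r)^{1/8}+r^{-7/8}\,\big]&\qquad\text{for }3\le r\le L\, .\label{e:m}
\end{align}
\end{Lem}

\begin{proof}
As a difference of solutions of the minimal surface equation, $w$ satisfies a uniformly elliptic equation in divergence form with no lower order terms. The Harnack inequality and interior estimates give $r|\nabla w|\le Cw$.

If $\eta\to0$ and $r\to\infty$, with $r\le2L$, then normalized rescalings of $w$ converge to a positive harmonic function on the universal cover of $\CC\setminus\{0\}$. This cover is conformally $\CC$, so the limit is constant. Hence $r|\nabla\log w|\le1/8$ once $r$ exceeds an absolute constant. For smaller $r$, the separation is close to $2\pi$. This gives \eqref{e:w}, and also
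\begin{equation}\label{e:dw}
|\nabla w|\le C\,r^{-7/8}\, .
\end{equation}

Suppose that \eqref{e:m} fails along a sequence with $\eta\to0$. Let $r_k$ maximize the ratio of $m(r)$ to the bracket in \eqref{e:m}; this maximum tends to infinity. Then $r_k\to\infty$ and $r_k<L/2$. Rescale the domain by $1/r_k$ and divide $\nabla u$ by $m(r_k)$. The resulting gradients are bounded by $\max\{|z|^{-1/8},|z|^{-7/8}\}$. By \eqref{e:dw}, the difference between consecutive sheets tends to zero.

A subsequence thus converges to the gradient of a harmonic function, and $u_1-iu_2$ converges to a single-valued holomorphic function. It is defined on $\{0<|z|<L'\}$, where $L'=\lim L/r_k\in[2,\infty]$. It obeys the same bound, and its modulus has maximum one on $\{|z|=1\}$. If $L'=\infty$, then it extends across $0$ and decays at infinity, so it vanishes. If $L'<\infty$, then it vanishes for $|z|>L'/2$, because $G/m(r_k)\to0$. Both are contradictions.
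\end{proof}

\section{Shifting up by one turn}

We next define a map $\tau$ that moves points of $M\cap\{x_3\le2\epsilon\}$ up by one turn.

\step{Outside the cores} Follow the vertical line up from $x$. If it meets $M$ twice below height $3\epsilon$, let $\tau(x)$ be the second intersection. Otherwise, $\tau(x)$ is undefined.

\step{On the strips} Suppose that $1\le|s|\le T+1$. By comparison with the helicoid, the second point of $M$ above $X(\zeta)$ is $X(\zeta+2\pi i+\xi(\zeta))$, where $\xi$ is $o(1)$ in $C^1$. Fix a smooth function $\chi(s)\in[0,1]$ that vanishes near $\{|s|\le1\}$ and equals one near $\{|s|\ge2\}$. For $|s|\le T+1$, set
\begin{equation}\label{e:tau}
\tau(X(\zeta))=X\big(\zeta+2\pi i+\chi(s)\,\xi(\zeta)\big)\, .
\end{equation}
This agrees with the vertical shift outside the core, and it preserves the normal for $|s|\le1$.

\begin{Lem}\label{l:tau}
The map $\tau$ has the following properties:
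\begin{enumerate}
\item If $x$ is outside the cores, then $M$ is transverse to the vertical segment from $x$ to $\tau(x)$. If $\tau(x)$ is undefined, the same holds for the segment up to height $3\epsilon$.
\item $\tau$ is an injective local diffeomorphism.
\item Given $a>0$ and $R$, the set of $x$ with $|z|\le R$ and $x_3\le\epsilon$, for which $\tau(x)$ is undefined or above height $a$, has compact closure in $M$.
\end{enumerate}
\end{Lem}

\begin{proof}
Property (1) is clear on the parts $|s|\le T+1$ of the strips. We claim that, for any other $x=(z,x_3)$, the slope of $M$ along the segment is at most $5e^{-T}+4\eta$.

If $z$ is at least $\delta/2$ from $P\cap\cS$, this is (M3). Otherwise, $d=|z-c(x_3)|\ge e^T\rho(x_3)$. By (M1), the claim holds up to height $\min\{x_3+d,3\epsilon\}$. If $d<3\epsilon$, then we apply \eqref{e:height} to the graphs that start at height $x_3+d/2$. It shows that they pass over $z$ at least twice between heights $x_3$ and $x_3+d$. So the segment ends below height $x_3+d$. This proves the claim, and hence (1).

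By (1) and \eqref{e:tau}, $\tau$ is a local diffeomorphism. It is injective on $\{|s|\le4\}$ in each strip, being $C^1$-close to a translation there. It is injective outside the cores, since $x$ is the second point below $\tau(x)$. Finally, $\tau$ maps each core into $\{|s|<3\}$. By the claim, no point outside the sets $\{|s|\le4\}$ is mapped there. This gives (2).

If (3) failed, then by (M2) there would be such points $x_k$ converging to a point $y\in P$. If $y\in\cS$, then the above shows that $\tau$ moves $x_k$ by at most $\max\{d,C\rho\}$, which tends to zero. If $y\notin\cS$, then the sheets through the $x_k$ converge to $P$ near $y$. So, for $k$ large, two of them lie above $x_k$ and below height $a$. Both cases are contradictions.
\end{proof}

\part{Properness: The weighted flux argument}

In this part we prove Theorem \ref{t:proper}. Section \ref{s:flux} gives the weighted flux inequality, which has an error term for each core. Section \ref{s:core} shows that these errors can be absorbed.

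\section{The flux inequality}\label{s:flux}

Given $a\in(0,\epsilon/10)$, let $F(t)$ be the continuous function that vanishes outside $[a,\epsilon]$, is linear on $[a,2a]$, and equals $\epsilon-t$ on $[2a,\epsilon]$. We also write $F$ for the function $F(x_3)$ on $M$. Let $\phi(z)\in[0,1]$ be a compactly supported Lipschitz function that is constant on the disk $D_{\delta/4}(p)$ for each $p\in P\cap\cS$. Note that $\phi\circ\tau=\phi$. We write $o_a(1)$ for terms that tend to zero as $a\to0$ when everything else, including $p$ and $\phi$, is fixed.

Orient the complement of the curves $\gamma$ in $M$ by the upward normal $\nn$. Set $Y(x)=\tau(x)-x$ and define
\begin{align}
e&=dA-dx_1\wedge dx_2=(1-\nn_3)\,dA\ge0\, ,\\
\beta&=\sum_{i=1}^3Y_i\,{*dx_i}-(Y_1\,dx_2-Y_2\,dx_1)\, ,\\
\bar F&=\int_0^1F(x_3+\lambda Y_3)\,d\lambda\, .
\end{align}
The point of these definitions is that $d\beta$ is the first variation of $e$ in the direction $Y$. Indeed, the coordinate functions are harmonic, so $d\big(\sum Y_i\,{*dx_i}\big)=(\operatorname{div}_MY)\,dA$. Consequently, wherever $|\nabla Y|$ is small,
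\begin{equation}\label{e:second}
|\tau^*e-e-d\beta|\le C\,|\nabla Y|^2\,dA\, .
\end{equation}
We will integrate the $2$-form
\begin{equation}
\cQ=\tau^*(Fe)-Fe-d(\bar F\beta)\, .
\end{equation}

Outside the cores, $M$ is locally the graph of a function $u$, and its image under $\tau$ is the graph of a function $u'>u$. Let $W=\sqrt{1+|\nabla u|^2}$, and let $W'$ and $\nn'$ be the corresponding quantities for $u'$. Here $Y$ is vertical, so
\begin{equation}\label{e:wflux}
\bar F\beta=\Big(\int_u^{u'}F\Big)\,{*dx_3}\, .
\end{equation}
This is the vertical flux, weighted by the separation. Where $\tau$ is undefined, we put $u'=\infty$ and $\tau^*(Fe)=0$, and we define $\bar F\beta$ by \eqref{e:wflux}. By Lemma \ref{l:tau}, $\phi^2\bar F\beta$ is Lipschitz off the curves $\gamma$ and has compact support in $M$.

\begin{Lem}\label{l:id}
Outside the cores, with $dz$ now denoting area in the plane,
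\begin{equation}\label{e:id}
\cQ=\Big[F(u')\,W'\,\big(1-\langle\nn,\nn'\rangle\big)+\big(F(u)-F(u')\big)\big(1-W^{-1}\big)\Big]\,dz\, .
\end{equation}
\end{Lem}

\begin{proof}
We have $\tau^*(Fe)-Fe=[F(u')(W'-1)-F(u)(W-1)]\,dz$. By \eqref{e:wflux} and the minimal surface equation,
\begin{equation}
d(\bar F\beta)=\Big[F(u')\,\frac{\langle\nabla u,\nabla u'\rangle}{W}-F(u)\,\frac{|\nabla u|^2}{W}\Big]\,dz\, .
\end{equation}
Now substitute $\langle\nabla u,\nabla u'\rangle/W=W'\langle\nn,\nn'\rangle-W^{-1}$ and $|\nabla u|^2/W=W-W^{-1}$.
\end{proof}

Let $\ell$ be the length of $[u,u']\cap[2a,\epsilon]$. We define two nonnegative measures on the part of $M\cap\{x_3\le\epsilon\}$ outside the cores:
\begin{equation}
d\mu=F(u')\,W'\,\big(1-\langle\nn,\nn'\rangle\big)\,dz\, ,\qquad d\sigma=\ell\,(1-W^{-1})\,dz\, .
\end{equation}
Let $\mu_p$ and $\sigma_p$ be their masses over $D_{\delta/4}(p)$. The error from the core of $p$ is
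\begin{equation}
\Err_p=\int_{\text{core}}|\cQ|+2\,\Big|\int_\gamma\bar F\,(Y_1\,dx_2-Y_2\,dx_1)\Big|\, .
\end{equation}

\begin{Pro}\label{p:flux}
We have
\begin{equation}\label{e:flux}
\int\phi^2\,d\mu+\frac12\int\phi^2\,d\sigma\le8\,\epsilon^3\int_{\CC}|\nabla\phi|^2+\sum_p\phi(p)^2\,\Err_p+o_a(1)\, .
\end{equation}
\end{Pro}

\begin{proof}
Since $\tau$ is injective, $\phi\circ\tau=\phi$, and $Fe\ge0$, we have
\begin{equation}
\int\phi^2\,\tau^*(Fe)\le\int\phi^2\,Fe\, .
\end{equation}
Apply Stokes' theorem to $\phi^2\bar F\beta$. Along each $\gamma$, the conormal terms from the two sides cancel. The terms $Y_1\,dx_2-Y_2\,dx_1$ add, because the orientation flips across $\gamma$. Therefore
\begin{equation}\label{e:st}
\int_{M\setminus\text{cores}}\phi^2\,\cQ\le\int|d\phi^2\wedge\bar F\beta|+\sum_p\phi(p)^2\,\Err_p\, .
\end{equation}

Let $\ell_0$ be the length of $[u,u']\cap[a,2a]$. On a vertical line transverse to $M$, the intervals $[u,u']$ cover each height at most twice. Summing over the sheets above a point $z$ therefore gives
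\begin{equation}\label{e:sum}
\sum\ell\le2\,\epsilon\qquad\text{and}\qquad\sum\ell_0\le2\,a\, .
\end{equation}

We have $F(u)-F(u')\ge\ell-\epsilon\,\ell_0/a$. If $\ell_0\ne0$, then $u\le2a$. For $z\notin P\cap\cS$, the slopes of the sheets over $z$ below height $2a$ tend to zero with $a$. By \eqref{e:id}, \eqref{e:sum} and dominated convergence, the left side of \eqref{e:st} is at least $\int\phi^2\,(d\mu+d\sigma)-o_a(1)$.

The form $d\phi$ vanishes on the cores. Elsewhere, we use that $\int_u^{u'}F\le\epsilon\,(\ell+\ell_0)$ and $|\nabla u|^2/W^2\le2\,(1-W^{-1})$ to get
\begin{equation}
|d\phi^2\wedge\bar F\beta|\le\tfrac12\,\phi^2\,d\sigma+\big(4\,\epsilon^2\,\ell\,|\nabla\phi|^2+2\,\epsilon\,\ell_0\,|\nabla\phi|\big)\,dz\, .
\end{equation}
The proposition now follows from \eqref{e:sum}.
\end{proof}

\section{Absorbing the errors from the cores}\label{s:core}

Fix $p\in P\cap\cS$. The goal of this section is:

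\begin{Pro}\label{p:err}
$\Err_p\le\dfrac CT\,(\mu_p+\sigma_p)+o_a(1)$.
\end{Pro}

In integrals over $\theta$, we write $F$ for $F(t(\theta))$. Set
\begin{equation}
\Theta=\int_{\{t(\theta)\le\epsilon\}}\rho^3\,d\theta\, .
\end{equation}
This number is finite, \underline{positive}, and independent of $a$ and $\phi$. We first show that errors of size $\Theta$ are harmless.

\begin{Lem}\label{l:theta}
$\Theta\le\dfrac CT\,\sigma_p+o_a(1)$.
\end{Lem}

\begin{proof}
Suppose that $3a\le t(\theta)\le\epsilon-8\rho$ and $2\le|s|\le T$. Then $\ell=2\pi\rho\,(1+o(1))$. Since $(1-\tanh|s|)\cosh^2s\ge1/2$, \eqref{e:W} gives $d\sigma\ge C^{-1}\rho^3\,ds\,d\theta$. Integrate over $s$ and $\theta$.

The heights below $3a$ contribute $o_a(1)$ to $\Theta$. The heights between $\epsilon-8\rho$ and $\epsilon$ correspond to a $\theta$-interval of bounded length. They contribute at most $C$ times as much as the preceding interval of unit length.
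\end{proof}

We will often move the point where $F$ is evaluated. Given $1\le N\le CT$, let $\Lambda_N(\theta)$ be the Lipschitz constant of $F$ on $[t(\theta)-N\rho,\,t(\theta)+N\rho]$. It is at most $\epsilon/a$ for $t(\theta)\le3a$, is at most one above that height, and vanishes for $t(\theta)>\epsilon+N\rho$. Since $\rho\le t$, it follows that
\begin{equation}\label{e:Lam}
\int\Lambda_N\,\rho^3\,d\theta\le C\,N\,\Theta+o_a(1)\, .
\end{equation}

\subsection{Reduction to second order terms}
Two quantities measure the failure of the strip to be periodic under a vertical translation:
\begin{equation}
f(\zeta)=q(\zeta+2\pi i)-q(\zeta)\, ,\qquad Z(\zeta)=z(\zeta+2\pi i)-z(\zeta)\, .
\end{equation}
Here $z(\zeta)$ is the horizontal part of $X(\zeta)$. The function $f$ is holomorphic and $Z$ is harmonic. By \eqref{e:W} and \eqref{e:q},
\begin{equation}\label{e:fZ}
C^{-1}\cosh s\,|f|\le|\nabla_\zeta Z|\le C\cosh s\,|f|\, ,\qquad |f|+|Z|=o(1)\,\rho\, .
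\end{equation}
Let $b(\theta)=Z(i\theta)$ be the horizontal drift of $\gamma$ in one turn.

\begin{Lem}\label{l:red}
We have
\begin{equation}
\Err_p\le C\int F\,\Big(|b|^2+\max_{|s|\le2}|f|^2\Big)\,d\theta+C\,\Theta+o_a(1)\, .
\end{equation}
\end{Lem}

\begin{proof}
Set $D(\theta)=|b|^2+\max_{|s|\le2}|f|^2$. On the core, $|Z|^2+|\nabla_\zeta Z|^2\le CD$. The function $\xi$ is determined by $z(\zeta+2\pi i+\xi)=z(\zeta)$. Differentiating this gives $\rho^2(|\xi|^2+|\nabla_\zeta\xi|^2)\le CD$ for $1\le|s|\le2$. Hence, by \eqref{e:tau}, $|\nabla_\zeta Y|^2\le CD$ on the core. Write
\begin{equation}
\cQ=\bar F\,(\tau^*e-e-d\beta)+(F\circ\tau-\bar F)\,\tau^*e+(\bar F-F)\,e-d\bar F\wedge\beta\, .
\end{equation}
On the core, $|Y|\le C\rho$ and $dA\le C\rho^2\,ds\,d\theta$. Therefore \eqref{e:second} gives
\begin{equation}
|\cQ|\le C\,\big(F\,D+\Lambda_{10}\,\rho^3\big)\,ds\,d\theta\, .
\end{equation}

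It remains to bound the integral over $\gamma$. Put $v(\theta)=z(i\theta)$. Along $\gamma$, we have $Y_1\,dx_2-Y_2\,dx_1=\im(\bar b\,v')\,d\theta$. Define
\begin{equation}
\alpha(\theta)=\int_\theta^{\theta+2\pi}\im\Big(\overline{\big(v(\vartheta)-v(\theta)\big)}\;v'(\vartheta)\Big)\,d\vartheta\, .
\end{equation}
Then $|\alpha|\le C\rho^2$ and
\begin{equation}
\alpha'=\im\big(\bar b\,v'(\theta+2\pi)\big)+\im\big(\bar b\,v'(\theta)\big)=2\im(\bar b\,v')+\im(\bar b\,b')\, .
\end{equation}
We integrate $\bar F\alpha'$ by parts, using that $|\partial_\theta\bar F|\le C\Lambda_{10}\,\rho$ and $|b|\,|b'|\le CD$. This bounds the integral over $\gamma$ by $C\int(FD+\Lambda_{10}\,\rho^3)\,d\theta$. The lemma follows from \eqref{e:Lam}.
\end{proof}

\subsection{The estimate for $f$}
The measure $\mu$ controls $f$ on a strip of width $T$. Since $f$ is holomorphic, we gain a factor of $1/T$ in the middle of this strip.

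\begin{Lem}\label{l:f}
We have
\begin{equation}
\int F\,\Big(\max_{|s|\le2}|f|^2+\int_{-T}^Te^{-|s|}\,|f|^2\,ds\Big)\,d\theta\le\frac CT\,\mu_p+\Theta+o_a(1)\, .
\end{equation}
\end{Lem}

\begin{proof}
Set $I=\iint_{|s|\le T}F\,|f|^2\,ds\,d\theta$. In this proof, we shift the argument of $F$ by at most $CT\rho$ in integrals whose other factor is $o(1)\rho^2$. By \eqref{e:Lam}, each such shift costs an error $E=o(1)\,\Theta+o_a(1)$.

The mean value inequality for $|f|^2$ on disks of radius $T/2$ gives
\begin{equation}\label{e:mv}
\int F\,\max_{|s|\le T/2}|f|^2\,d\theta\le\frac CT\,I+E\, .
\end{equation}

Suppose next that $2\le|s|\le T+1$. Up to a common sign, $\nn$ and $\nn'$ are the normals $\nu(\zeta)$ and $\nu(\zeta+\xi)$. Consequently,
\begin{equation}\label{e:xi}
|\xi|\le C\cosh s\,|\nn-\nn'|\, .
\end{equation}
We also have $|Z|\le C\rho\cosh s\,|\xi|$ and $dz\ge C^{-1}\rho^2\cosh^2s\,ds\,d\theta$. Combining these gives
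\begin{equation}
\frac{|Z|^2}{\cosh^2s}\,ds\,d\theta\le C\,\big(1-\langle\nn,\nn'\rangle\big)\,dz\, .
\end{equation}
Since $Z$ is harmonic, \eqref{e:fZ} and the interior gradient estimate bound $|f(\zeta)|^2$ by $C$ times the integral of the left side over the unit disk about $\zeta$, for $3\le|s|\le T$. Hence the part of $I$ with $|s|\ge3$ is at most $C\mu_p+E$.

By \eqref{e:mv}, the rest of $I$ is at most $CI/T+E$. As $T$ is large, we get $I\le C\mu_p+E$. The lemma follows from \eqref{e:mv}, since $e^{-|s|}\le1/T$ for $|s|\ge T/2$.
\end{proof}

\subsection{The estimate for the drift}
The drift $b$ cannot be controlled by $\mu$ alone. A slightly tilted helicoid drifts, even though its sheets are nearly parallel far from the axis. However, those sheets are then tilted as well, and the tilt is seen by $\sigma$.

\begin{Lem}\label{l:b}
$\displaystyle\int F\,|b|^2\,d\theta\le\frac CT\,(\mu_p+\sigma_p)+C\,\Theta+o_a(1)$.
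\end{Lem}

\begin{proof}
We first dispose of the heights near the top and the bottom. Where $F\le4e^T\rho$, we have $F|b|^2\le\rho^3$ by \eqref{e:fZ}. Given $a_1>0$, the heights $t(\theta)\le a_1$ contribute at most $C\epsilon\,a_1^2$, whatever $a$ is. It is therefore enough to treat the heights with $t(\theta)\ge a_1$ and $\epsilon-t(\theta)\ge4e^T\rho$, for $a$ small depending on $a_1$. We then let $a_1\to0$.

Fix such a $\theta$, write $t=t(\theta)$, and dilate so that $\rho=1$. Set $L=(\epsilon-t)/4=F/4\ge e^T$. By \eqref{e:W},
\begin{equation}\label{e:per}
2\,|b|\le\Big|\int_{i\theta}^{i\theta+2\pi i}g\,dh\Big|+\Big|\int_{i\theta}^{i\theta+2\pi i}g^{-1}dh\Big|\, .
\end{equation}
We estimate the first integral by moving the path out along the side $s<0$, where $g$ is small. The second is treated in the same way on the side $s>0$.

Let $u$ be the multi-valued graph on the side $s<0$. Let $\zeta_0=-T+i\theta$, and let $(r_0,\psi_0)$ be the polar coordinates of $X(\zeta_0)$, so that $r_0\approx e^T/2$ and $\psi_0\approx0$. Define $\cA(\theta)\subset M$ to be the graph of $u$ over
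\begin{equation}
\{r_0/2\le r\le2L,\ |\psi|\le6\pi\}\, .
\end{equation}
On $\cA(\theta)$, we have $u'=u+w$. By \eqref{e:height}, both $u$ and $u'$ are at most $t+L$. As $\theta$ ranges over a compact set, the $\cA(\theta)$ lie in a compact subset of $M$, so $u\ge2a$ once $a$ is small. Thus $F(u')\ge3L$ and $\ell=w$ on $\cA(\theta)$. Let $G$ be as in Lemma \ref{l:growth}. Interior estimates for $u$ and \eqref{e:w} give
\begin{equation}\label{e:lower}
L\int_{\cA(\theta)}|\nabla w|^2\le C\,\mu(\cA(\theta))\qquad\text{and}\qquad L^{15/8}\,G^2\le C\,\sigma(\cA(\theta))\, .
\end{equation}

\step{Moving the path through the strip} By Cauchy's theorem,
\begin{equation}\label{e:cau}
\int_{i\theta}^{i\theta+2\pi i}g\,dh=\int_{-T}^0e^{s+i\theta}f(s+i\theta)\,ds+\int_{\zeta_0}^{\zeta_0+2\pi i}g\,dh\, .
\end{equation}
The square of the first term on the right is at most $\int_{-T}^0e^{-|s|}|f|^2\,ds$. In the second term, we move the upper endpoint to $\zeta_0+2\pi i+\xi$, which lies vertically above $X(\zeta_0)$. By \eqref{e:xi}, this changes the integral by at most $C\,|\nabla w|(r_0,\psi_0)$.

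\step{Moving the path through the graph} On the graph, the closed form $g\,dh$ has coefficients that are smooth functions of $\nabla u$ and vanish to second order at $\nabla u=0$. Given $R\in[r_0,L]$, replace the path by one that goes out along a ray to radius $R$, goes once around, and comes back along the same ray on the next turn. The two rays nearly cancel, so the integral is at most
\begin{equation}\label{e:rays}
C\int_{r_0}^Rm(r)\,|\nabla w|(r,\psi_0)\,dr+C\,R\,m(R)^2\, .
\end{equation}

Put $\lambda=L^{1/8}G$, and let $R$ be the point of $[r_0,L]$ closest to $\lambda^{-4/3}$. Then $m(r)\le Cr^{-7/8}$ on $[r_0,R]$. This follows from \eqref{e:m} if $R>r_0$, and from the closeness to the helicoid if $R=r_0$. Hence
\begin{equation}
R\,m(R)^2\le C\,R^{-3/4}\le C\,\big(\lambda+L^{-3/4}\big)\, .
\end{equation}

Interior estimates bound $r^2|\nabla w|^2(r,\psi_0)$ by $C$ times the integral of $|\nabla w|^2$ over the disk of radius $r/2$ about this point. By the Cauchy-Schwarz inequality, the first term in \eqref{e:rays} is then at most
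\begin{equation}
C\,r_0^{-7/8}\Big(\int_{\cA(\theta)}|\nabla w|^2\Big)^{1/2}\, .
\end{equation}
The error $C|\nabla w|(r_0,\psi_0)$ from moving the endpoint obeys the same bound.

We now square, multiply by $F=4L$, and use \eqref{e:lower}. Note that
\begin{equation}
L\,\big(\lambda^2+L^{-3/2}\big)=L^{5/4}G^2+L^{-1/2}\le C\,L^{-5/8}\,\sigma(\cA(\theta))+1\, ,
\end{equation}
and that $r_0^{-7/4}$ and $L^{-5/8}$ are both at most $1/T$. Undoing the dilation, we get
\begin{equation}\label{e:level}
F\,\Big|\int_{i\theta}^{i\theta+2\pi i}g\,dh\Big|^2\le C\,F\int_{-T}^0e^{-|s|}|f|^2\,ds+\frac CT\,(\mu+\sigma)(\cA(\theta))+C\,\rho^3\, .
\end{equation}

\step{The sets $\cA(\theta)$ have bounded overlap} Given $x\in\cA(\theta)$, follow the curve in $M$ along which $z-c(x_3)$ moves radially toward $0$, and stop when $|z-c(x_3)|=3\rho(x_3)$. This curve depends only on $x$, and not on $\theta$.

Since $c$ is $\eta$-Lipschitz, on the graph of $u$ the map $z-c(u)$ differs from $z-c(t)$ by $o(1)\,r$, and its derivative is close to the identity. The curve therefore stays in this graph, with $|\psi|\le7\pi$. It ends at a point of the strip whose $\theta$-coordinate is within $8\pi$ of $\theta$. Thus each $x$ lies in $\cA(\theta)$ for a set of $\theta$ of measure at most $16\pi$, and
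\begin{equation}
\int(\mu+\sigma)(\cA(\theta))\,d\theta\le16\pi\,(\mu_p+\sigma_p)\, .
\end{equation}
The lemma follows by integrating \eqref{e:level} over $\theta$ and using Lemma \ref{l:f}.
\end{proof}

\begin{proof}
(of Proposition \ref{p:err}.) Lemmas \ref{l:red}, \ref{l:f} and \ref{l:b} give
\begin{equation}
\Err_p\le\frac CT\,(\mu_p+\sigma_p)+C\,\Theta+o_a(1)\, .
\end{equation}
Now apply Lemma \ref{l:theta}.
\end{proof}

\section{The proof of Theorem \ref{t:proper}}

\begin{proof}
(of Theorem \ref{t:proper}.) Fix $T$ so that $C/T\le1/4$ in Proposition \ref{p:err} and Lemma \ref{l:theta}. The disks $D_{\delta/4}(p)$ are disjoint, $\phi$ is constant on each of them, and only finitely many meet its support. We can therefore absorb the errors in \eqref{e:flux} to get
\begin{equation}
\frac14\int\phi^2\,d\sigma\le8\,\epsilon^3\int_\CC|\nabla\phi|^2+o_a(1)\, .
\end{equation}
Fix $p_0\in P\cap\cS$ and let $\Theta>0$ be the number associated to $p_0$. Suppose that $\phi(p_0)=1$. Applying Lemma \ref{l:theta} and letting $a\to0$ gives
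\begin{equation}\label{e:last}
\Theta\le8\,\epsilon^3\int_\CC|\nabla\phi|^2\, .
\end{equation}

By (M1), the disks $D_{\delta/2}(p)$ are disjoint. Hence there is a $2$-Lipschitz map $\Pi:\CC\to\CC$ that is the identity outside these disks and collapses each $D_{\delta/4}(p)$ to $p$. It moves points by at most $\delta/4$. Let $\phi_R$ be the logarithmic cutoff that equals one on $D_R(p_0)$ and vanishes outside $D_{R^2}(p_0)$. Then $\phi=\phi_R\circ\Pi$ is admissible, and $\int|\nabla\phi|^2\le C/\log R$. For $R$ large, this contradicts \eqref{e:last}.
\end{proof}

\part{The proofs of the main results}

\section{Theorem \ref{t:main} and its consequences}

\begin{proof}
(of Theorem \ref{t:main}.) Let $\mathcal I=x_3(\cS)$ be the set of heights of the singular planes. Given $p\in\cS$, let $\gamma$ be a subsequential limit of the curves $\gamma_j$ from Proposition \ref{p:col}. It passes through $p$ and through all heights within $\delta$ of $x_3(p)$. The tangent planes of $\Sigma_j$ along $\gamma_j$ are vertical, while near a regular point of a singular plane they become horizontal. Thus
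\begin{equation}\label{e:inS}
\text{every point of $\gamma$ whose height is in $\mathcal I$ belongs to $\cS$.}
\end{equation}
Since $\cS$ is closed and $\delta$ does not depend on $p$, it follows from \eqref{e:inS} that $\mathcal I$ is closed.

By Theorem \ref{t:proper} and its mirror image, no interval of $\RR\setminus\mathcal I$ has a finite endpoint. As $\mathcal I$ is not empty, we get $\mathcal I=\RR$. So every horizontal plane is singular, which gives (A).

By \eqref{e:inS}, all of $\gamma$ lies in $\cS$. By (2) in Proposition \ref{p:col}, there are no other singular points within horizontal distance $\delta$ of $\gamma$. Hence $\cS$ is a union of Lipschitz graphs over the $x_3$-axis that are at least $\delta$ apart in each plane. Finally, the proposition shows that these graphs are locally $\eta$-Lipschitz for every $\eta>0$. They are therefore vertical lines, which gives (B).
\end{proof}

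\begin{proof}
(of Theorem \ref{t:lp}.) By items 1--3 of theorem 1.1 in \cite{MePRs1}, the dilated surfaces are compact and have their boundaries in the boundaries of balls whose radii go to infinity. The ambient metrics converge to the Euclidean one, and the injectivity radii of the surfaces are at least $1-1/n$. The chord-arc bound of \cite{MeRo2}, recalled as theorem 2.2 in \cite{MePRs1}, gives \eqref{e:sc} after one further fixed dilation.

The two alternatives in the statement are items 4 and 5 of theorem 1.1 in \cite{MePRs1}. In the only other alternative, item 6, the curvatures blow up and the limit has a non-flat leaf. This is ruled out by (A) in Theorem \ref{t:main}.
\end{proof}

\begin{proof}
(of Corollary \ref{c:ball}.) Otherwise, we get a sequence satisfying \eqref{e:sc} whose curvatures blow up in $B_R$ and which, after passing to a subsequence, misses a fixed ball of radius $r/2$. This is impossible, since by Theorem \ref{t:main} a further subsequence converges to a foliation of all of $\RR^3$.
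\end{proof}

\end{document}
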